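\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ca}{\curvearrowright}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathbf e}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title{Rigidity results and counterexamples for the Neshveyev--St\o rmer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Neshveyev and St\o rmer conjectured that a free weakly mixing action $\G\ca X$ of an abelian group is determined by the inclusion $L(\G)\subset L^\infty(X)\rtimes\G$. We show that the conjecture is false for $\G=\bigoplus_{\mathbb N}\mathbb Z/2\mathbb Z$. We prove it when $\G$ is not a torsion group and the action has a nontrivial mixing factor, hence for all mixing transformations. For icc groups we prove rigidity of all nontrivial fibrewise mixing extensions of free ergodic actions, without the distality hypothesis of Chifan and Das. This covers all free ergodic actions of positive entropy, and the same argument confirms the entropy conjecture of Neshveyev and St\o rmer. Finally, we show that rigidity fails for profinite actions of icc groups.
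\end{abstract}

\section{Introduction}

The group measure space construction of Murray and von Neumann turns a free ergodic probability measure preserving (pmp) action $\G\ca X$ of a countably infinite group into a II$_1$ factor $L^\infty(X)\rtimes\G$. This factor is generated by the Cartan subalgebra $L^\infty(X)$ and by the group algebra $L(\G)=\{u_g\}_{g\in\G}''$. The position of the former encodes precisely the orbit equivalence relation. This paper is concerned with what the position of the latter encodes.

Let $\La\ca Y$ be another pmp action, with canonical unitaries $v_\la$, and let $\Theta:L^\infty(X)\rtimes\G\to L^\infty(Y)\rtimes\La$ be a $*$-isomorphism with $\Theta(L(\G))=L(\La)$. We call $\Theta$ \emph{standard} if there are a unitary $w\in L(\La)$, a character $\eta$ of $\G$ and an isomorphism $\delta:\G\to\La$ such that
\[
w\Theta(L^\infty(X))w^*=L^\infty(Y),\qquad w\Theta(u_g)w^*=\eta(g)v_{\delta(g)}\quad(g\in\G).
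\]
The two actions are then conjugate through $\delta$. We say that $\G\ca X$ is \emph{NS-rigid} if every such $\Theta$, for every $\La\ca Y$, is standard.

Neshveyev and St\o rmer \cite{NS02} studied free weakly mixing actions of abelian groups. Their main conjecture is that two such actions are conjugate, up to an isomorphism of the groups, as soon as some $\Theta$ as above exists. They proved this when $\Theta(L^\infty(X))$ is unitarily conjugate to $L^\infty(Y)$. They also proposed a stronger conjecture, that all automorphisms of the inclusion are standard, and a weaker one, that the inclusion determines the entropy.

Positive answers were found by Popa for Bernoulli and, more generally, clustering actions \cite{Po04}, and by Boutonnet for mixing Gaussian actions \cite{Bo12}. For many nonamenable groups, further examples come from uniqueness theorems for Cartan subalgebras such as \cite{OP07,PV11}. Chifan and Das \cite[Theorem 1.2]{CD19} gave a criterion for arbitrary icc groups: NS-rigidity holds when the maximal distal factor is free and the action is a nontrivial mixing extension of it. They left open the cases of mixing actions and of profinite actions, and expected positive answers in both.

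Our first result dispenses with distality.

\begin{thm}\label{A}
Let $\G\ca X$ be an ergodic action of an infinite group which is a nontrivial fibrewise mixing extension of a free action $\G\ca X_0$. Assume either that $\G$ is icc, or that $\G$ is abelian and $\G\ca X$ is weakly mixing. Then $\G\ca X$ is NS-rigid.
\end{thm}

\noindent For example, if $\G$ is icc then $\G\ca X_0\times Z$ is NS-rigid for \emph{every} free ergodic action on $X_0$ and \emph{every} nontrivial mixing action on $Z$.

The word ``fibrewise'' (Definition \ref{defmix}) requires a comment. In \cite{CD19} mixing extensions are defined by a weaker $L^2$ condition. However, the proof there passes through an intertwining statement which fails under that condition; see the remark after Lemma \ref{mixlem}. The concrete examples of \cite{CD19} are fibrewise mixing. For icc groups we show that the $L^2$ condition suffices when $\G\ca X_0$ is a translation action on a compact group. We do not know whether it suffices for a general distal $X_0$.

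Since $X_0$ is now arbitrary, it can be taken to be a relative Pinsker factor. Together with work of Seward \cite{Se18} this gives the following. The second part confirms the entropy conjecture of \cite{NS02}.

\begin{cor}\label{ent}
\begin{enumerate}
\item Every free ergodic action of an icc group with positive Rokhlin entropy is NS-rigid. So is every free weakly mixing action of an abelian group with positive entropy.
\item For free ergodic actions of infinite abelian groups, the entropy is an invariant of the inclusion $L(\G)\subset L^\infty(X)\rtimes\G$.
\end{enumerate}
\end{cor}

\noindent In \cite{CD19} distality serves to recognize $L^\infty(X_0)\rtimes\G$ through iterated quasinormalizers. We show instead that the mixing property itself forces this subalgebra to come from a factor of $\La\ca Y$ (Theorem \ref{graded}).

Theorem \ref{A} says nothing about a mixing action which has no proper free factor. For abelian groups we reach such actions by a different method.

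\begin{thm}\label{B}
Let $\G$ be an abelian group with an element of infinite order. Every free weakly mixing action of $\G$ with a nontrivial mixing factor is NS-rigid. In particular, the conjectures of Neshveyev and St\o rmer hold for all mixing actions of $\mathbb Z^d$.
\end{thm}

\noindent The proof rests on a gap phenomenon. If an automorphism $\Theta$ of the inclusion is close to the identity, then $|\tau(\Theta(u_g)u_g^*)|$ is close to $0$ or to $1$, uniformly in $g$. We apply this to the dual action of $\widehat\La$, which plays the role of a deformation in the sense of Popa.

In full generality, however, the conjecture is false.

\begin{thm}\label{C}
The group $\G=\bigoplus_{\mathbb N}\mathbb Z/2\mathbb Z$ has two free weakly mixing actions $\G\ca X$ and $\G\ca X'$ with the following properties.
\begin{enumerate}
\item There is a $*$-isomorphism $L^\infty(X)\rtimes\G\to L^\infty(X')\rtimes\G$ which maps $L(\G)$ onto $L(\G)$.
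\item The actions are not conjugate through any automorphism of $\G$. In fact, no automorphism of $\G$ makes their Koopman representations unitarily equivalent.
\end{enumerate}
\end{thm}

\noindent The actions are explicit inverse limits of finite sets along quadratic maps over $\mathbb F_4$. The isomorphism induces a non-affine map of $\widehat\G$ built from matrix inversion. Non-affine maps of compact abelian groups also underlie the recent counterexamples to Connes' rigidity conjecture due to OpenAI and to Zhou (see \cite{Zh26}), although the construction here is different.

Lastly, we observe that a classification theorem of Masuda and Tomatsu \cite{MT06} answers the question on profinite actions \cite[Problem 4.11]{CD19} in the negative.

\begin{prop}\label{D}
There are infinitely many pairwise non-isomorphic icc groups with free ergodic profinite actions whose inclusions $L(\G)\subset L^\infty(X)\rtimes\G$ are all isomorphic.
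\end{prop}

\section{Preliminaries}

All groups are countable, and all actions are pmp actions on standard probability spaces. We write $\tau$ for the trace and $E_Q$ for the trace preserving expectation onto a subalgebra $Q$. Statements from \cite{CD19} are numbered as in the arXiv version.

\subsection{Intertwining in crossed products}

Let $N=A_0\rtimes\G$ with $A_0$ abelian. We say that a bounded sequence $(z_n)$ in $N$ \emph{escapes} if $\|E_{A_0}(z_nu_g^*)\|_2\to0$ for every $g\in\G$.

\begin{thm}[{\cite[Theorem 2.1, Corollary 2.3]{Po03}, \cite[Theorem A.1]{Po01}}]\label{popa}
Let $C\subseteq N$ be an abelian von Neumann subalgebra with no escaping sequence of unitaries. Then there are projections $p\in C$ and $q\in A_0$, a unital normal $*$-homomorphism $\psi:Cp\to A_0q$, and a nonzero partial isometry $v\in qNp$ with $\psi(c)v=vc$ for all $c\in Cp$. If moreover $N$ is a factor and $C$, $A_0$ are Cartan subalgebras, then they are unitarily conjugate.
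\end{thm}

\noindent In this situation we write $C\prec_NA_0$.

\subsection{Criteria for conjugacy}

In the proofs of our positive results we suppress $\Theta$ and write
\begin{equation}\label{setting}
M=A\rtimes_\sigma\G=B\rtimes_\alpha\La,\qquad P=L(\G)=L(\La),
\end{equation}
where $A=L^\infty(X)$, $B=L^\infty(Y)$, $\G$ is infinite, and $\G\ca X$ is free and ergodic. As $M$ is a factor, the two canonical traces agree and $\La\ca Y$ is ergodic. The group $\La$ is infinite, and it is icc or abelian whenever $\G$ is. We also note that an action of an abelian group whose crossed product is a factor is faithful and ergodic, hence free.

\begin{thm}[\cite{CD19,NS02}]\label{crit}
In the setting \eqref{setting}, assume that $\La\ca Y$ is free and that $A$ and $B$ are unitarily conjugate in $M$. If $\G$ is icc, or if $\G$ is abelian and $\G\ca X$ is weakly mixing, then the identification \eqref{setting} is standard.
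\end{thm}

\noindent The icc case is \cite[Theorem 4.5]{CD19}, which relies on \cite[Theorem 3.1]{IPV10}. In the abelian case $P$ is singular in $M$, so $\La\ca Y$ is also weakly mixing \cite[Theorem 2.1]{NS02}, and \cite[Theorems 4.1 and 4.2]{NS02} apply.

\subsection{Two notions of mixing extension}

Let $\G\ca X_0$ be a factor of $\G\ca X$. Put $A_0=L^\infty(X_0)$ and $N=A_0\rtimes\G\subseteq M=A\rtimes\G$.

\begin{defn}\label{defmix}
The extension $X\to X_0$ is \emph{mixing} if for all $a,a'\in A\ominus A_0$ we have $\lim_{g\to\infty}\|E_{A_0}(a\sigma_g(a'))\|_2=0$. It is \emph{fibrewise mixing} if for all $a,a'\in A\ominus A_0$ and $\ve>0$ there is a projection $q\in A_0$ with $\tau(q)>1-\ve$ such that
\[
\lim_{g\to\infty}\|E_{A_0}(qa\,\sigma_g(qa'))\|_\infty=0.
\]
\end{defn}

\noindent The first notion is that of \cite{CD19}, and it is implied by the second. The distinction between mean and pointwise relative mixing goes back to Rudolph \cite{Ru04}.

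\begin{lem}\label{suff}
Let $\pi$ be a mixing unitary representation of $\G$ on a separable Hilbert space $\mathcal H$. If $L^2(X)\ominus L^2(X_0)$ admits a $\G$-equivariant $A_0$-linear isometry into $L^2(X_0)\otimes\mathcal H$, then $X\to X_0$ is fibrewise mixing. In particular, this holds for $X=X_0\times Z$ with $\G\ca Z$ mixing.
\end{lem}

\begin{proof}
View the image of $a\in A\ominus A_0$ as a function $\xi_a:X_0\to\mathcal H$. Then
\[
E_{A_0}(a\sigma_g(a'))(x)=\langle\pi(g)\xi_{a'}(g^{-1}x),\xi_{a^*}(x)\rangle .
\]
Take for $q$ a set of measure $>1-\ve$ on which $\xi_{a'}$ and $\xi_{a^*}$ have relatively compact range. The coefficients of $\pi$ tend to zero uniformly on compact sets of vectors.
\end{proof}

The next lemma is a variant of Popa's argument in \cite[Theorem 3.1]{Po03}. Part (a) is \cite[Lemma 2.7]{CD19}.

\begin{lem}\label{mixlem}
Let $(z_n)\subset N$ be an escaping sequence. Assume that (a) $X\to X_0$ is mixing and $z_n\in L(\G)$, or (b) $X\to X_0$ is fibrewise mixing. Then
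\[
\|E_N(xz_ny)-E_N(x)z_nE_N(y)\|_2\to0\quad\text{for all }x,y\in M.
\]
\end{lem}

\begin{proof}
We may assume that $x,y\perp N$. We have
\[
\|E_N(xz_ny)\|_2\le\|z_n\|_\infty\min(\|x\|_2\|y\|_\infty,\|x\|_\infty\|y\|_2).
\]
Approximating first $x$ and then $y$, and using that $E_N$ is $N$-bimodular, we reduce to $x=a$ and $y=a'$ in $A\ominus A_0$. In case (b) we may further replace $a,a'$ by $qa,qa'$. If $z_n=\sum_gz_{n,g}u_g$, then
\begin{equation}\label{fourier}
\|E_N(az_na')\|_2^2=\sum_g\|E_{A_0}(a\sigma_g(a'))z_{n,g}\|_2^2 .
\end{equation}
In case (a) the $z_{n,g}$ are scalars. So in both cases the sum is at most $\sum_g\kappa(g)\|z_{n,g}\|_2^2$ for some $\kappa\in c_0(\G)$, and this tends to zero.
\end{proof}

\noindent{\bf Remark.} Mixing is not enough in (b). Let $T$ be the Bernoulli shift on $X_0=\{\pm1\}^{\mathbb Z}$ with equal weights, and let $R$ be a mixing transformation of a diffuse space $Z$. Consider the extension $(x,z)\mapsto(Tx,R^{x_0}z)$, whose cocycle $\phi_n(x)$ is the simple random walk. The extension is mixing, because $|\phi_n|\to\infty$ in probability. By recurrence, the subrelation $\{(x,T^nx):\phi_n(x)=0\}$ has infinite classes. Its von Neumann algebra therefore contains escaping unitaries, and yet it commutes with $L^\infty(Z)\not\subseteq N$. This also shows that \cite[Theorem 2.9]{CD19} needs more than the $L^2$ condition.

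\section{Mixing extensions of free actions}

\subsection{Intermediate subalgebras with a mixing property}

An intermediate subfactor of $L(\La)\subset L^\infty(Y)\rtimes\La$ need not come from a factor of the action, even for weakly mixing actions of icc groups \cite{CF26}. We show that it does if it satisfies the conclusion of Lemma \ref{mixlem}(a).

\begin{thm}\label{graded}
Let $\La$ be an infinite group which is icc or abelian, let $\La\ca Y$ be ergodic, and put $B=L^\infty(Y)$ and $M=B\rtimes\La$. Let $L(\La)\subseteq N\subseteq M$ be a factor such that
\begin{equation}\label{mult}
\lim_{\la\to\infty}\|E_N(xv_\la y)-E_N(x)v_\la E_N(y)\|_2=0\quad\text{for all }x,y\in M.
\end{equation}
Then $N=(B\cap N)\rtimes\La$.
\end{thm}

\begin{proof}
Write $E=E_N$ and $x^\la=v_\la xv_\la^*$. The elements $E(b)v_\la$ with $b\in B$ span a dense subspace of $N$. Hence, as in \cite[Theorem 3.2]{CD19}, it suffices to show that $E(B)\subseteq B$.

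Let $Q=E(B)''$. This algebra is normalized by $\La$, and $N=Q\vee L(\La)$. For $b,c\in B$, apply $E$ to the identity $bc^\la=c^\la b$. By \eqref{mult} and its adjoint we get $\|[E(b),E(c)^\la]\|_2\to0$. The Leibniz rule and Kaplansky's density theorem then give
\begin{equation}\label{asab}
\lim_{\la\to\infty}\|[x,y^\la]\|_2=0\quad\text{for all }x,y\in Q.
\end{equation}

Assume first that $\La$ is abelian, and let $y\in Q$. The F\o lner averages of the $y^\la$ converge in $\|\cdot\|_2$ to some $\bar y\in Q$ which commutes with $L(\La)$. By \eqref{asab} it also commutes with $Q$. So it is central in $N$, hence scalar. Thus $\tau(v_\mu^*y)=\tau(v_\mu^*\bar y)=0$ for $\mu\ne1$. For $b,c\in B$ and $\mu\ne1$ it follows that
\[
\langle E(b),cv_\mu\rangle=\tau(v_\mu^*E(c)^*E(b))=0 .
\]
Hence $E(b)\in B$.

Assume now that $\La$ is icc. If $Q\subseteq B$ we are done. Otherwise choose $x\in Q$ with $\|x\|_\infty\le1$ and $\mu\ne1$ such that $x_\mu=E_B(xv_\mu^*)\ne0$. Let $C=E_B(Q)''$, a $\La$-invariant subalgebra of $B$, and put
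\[
\delta=\inf\{\|E(c)\|_2^2/\|c\|_2^2\;:\;0\ne c\in C_+\}.
\]

\begin{claim}\label{cl1} We have $\delta>0$. \end{claim}

\noindent\emph{Proof of Claim \ref{cl1}.}
Since $\La$ is icc, Neumann's lemma shows that every finite subset of $\La\setminus\{1\}$ is disjoint from one of its conjugates. So there are $\la_n\in\La$ such that $\la_n\nu\la_n^{-1}\to\infty$ and $\la_n^{-1}\nu\la_n\to\infty$ for all $\nu\ne1$. Let $y\in Q$ and $c=E_B(y)$. Then
\[
\|E_B(xy^{\la_n}v_\mu^*)-x_\mu c^{\mu\la_n}\|_2\to0,\qquad
\|E_B(y^{\la_n}xv_\mu^*)-c^{\la_n}x_\mu\|_2\to0 .
\]
Indeed, for $x,y\in M$ with finite Fourier support both differences are eventually zero, and the general case follows by approximation. Put $\mu_n=\la_n^{-1}\mu\la_n$ and $h_n=(|x_\mu|^2)^{\la_n^{-1}}$, so that $\mu_n\to\infty$ and $0\le h_n\le1$. By \eqref{asab},
\begin{equation}\label{partial}
\|h_n(c^{\mu_n}-c)\|_2\to0 .
\end{equation}
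The elements $c\in B$ satisfying \eqref{partial} form a von Neumann algebra, so \eqref{partial} holds for all $c\in C$.

Passing to a subsequence, we may assume that $h_n\to h$ weakly. For $c\in C_+$, relations \eqref{partial} and \eqref{mult} give
\[
\begin{split}
\tau(hc^2)=\lim_n\tau(h_ncc^{\mu_n})&\le\limsup_n\tau(cc^{\mu_n})\\
&=\limsup_n\tau(E(c)E(c)^{\mu_n})\le\|E(c)\|_2^2 .
\end{split}
\]
The right side is unchanged when $c$ is replaced by $c^\la$. By ergodicity, $\tau(c^2)1$ lies in the closed convex hull of the $(c^2)^\la$. Hence $\tau(h)\|c\|_2^2\le\|E(c)\|_2^2$, and $\tau(h)=\|x_\mu\|_2^2>0$. \hfill$\blacksquare$

\begin{claim}\label{cl2} We have $\delta=1$. \end{claim}

\noindent\emph{Proof of Claim \ref{cl2}.}
If $c\in C_+$ then $cc^\la\in C_+$. By \eqref{mult}, as $\la\to\infty$,
\[
\delta\,\tau(c^2(c^2)^\la)\le\|E(cc^\la)\|_2^2=\tau\big(E(c)^2(E(c)^2)^\la\big)+o(1).
\]
Apply the invariant mean on the weakly almost periodic functions of $\La$. It vanishes on $c_0(\La)$. Since $L(\La)'\cap M=\mathbb C$, it sends $\la\mapsto\tau(yy^\la)$ to $\tau(y)^2$. We obtain $\delta\|c\|_2^4\le\|E(c)\|_2^4$ for all $c\in C_+$. Thus $\delta\le\delta^2$, and Claim \ref{cl1} gives $\delta=1$. \hfill$\blacksquare$
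\vskip 0.05in

Claim \ref{cl2} says that $C\subseteq B\cap N$. If $b\in B\ominus(B\cap N)$, then $E_B(E(b))\in C$, so $\|E(b)\|_2^2=\langle E_B(E(b)),b\rangle=0$. Therefore $E(B)=B\cap N\subseteq B$.
\end{proof}

\subsection{Unitary conjugacy of the Cartan subalgebras}

Theorem \ref{A} follows from Theorem \ref{crit} and the next result, which needs no weak mixing assumption.

\begin{thm}\label{cartan}
In the setting \eqref{setting}, let $\G$ be icc or abelian. Assume that $X\to X_0$ is a nontrivial fibrewise mixing extension and that $\G\ca X_0$ is free. Put $A_0=L^\infty(X_0)$ and $N=A_0\rtimes\G$. Then $N=B_0\rtimes\La$, where $B_0=L^\infty(Y_0)$ for a free factor $\La\ca Y_0$ of $\La\ca Y$. Moreover, there is a unitary $w\in N$ with $wA_0w^*=B_0$ and $wAw^*=B$.
\end{thm}

\begin{proof}
As $\la\to\infty$, the unitaries $v_\la\in L(\G)$ tend to zero weakly, so they escape. By Lemma \ref{mixlem}(a) and Theorem \ref{graded} we have $N=B_0\rtimes\La$, where $B_0=B\cap N=L^\infty(Y_0)$.

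Since $N\ne M$, there is a nonzero $b\in B\ominus B_0$, and $b\perp N$. Every unitary $z\in B_0$ satisfies
\begin{equation}\label{central}
\|E_N(b^*zb)\|_2=\|E_N(b^*b)\|_2>0 .
\end{equation}
By Lemma \ref{mixlem}(b), $B_0$ has no escaping sequence of unitaries. So $B_0\prec_NA_0$.

\begin{claim}\label{cl3} The action $\La\ca Y_0$ is free. \end{claim}

\noindent\emph{Proof of Claim \ref{cl3}.}
For abelian $\La$ this holds because $N$ is a factor. Let $\La$ be icc, and take $p,q,\psi,v$ as in Theorem \ref{popa} for $C=B_0$. The projection $vv^*$ belongs to $\psi(B_0p)'\cap qNq$, in which $A_0q$ is maximal abelian. In a finite von Neumann algebra, every projection is equivalent to one in a given maximal abelian subalgebra \cite{Ka84}. So we may assume that $r=vv^*\in A_0$.

Multiplication identifies $rL^2(N)$ with $L^2(A_0r)\otimes L^2(P)$, and $L^2(N)$ with $L^2(B_0)\otimes L^2(P)$. Left multiplication by $v^*$ is a right $P$-linear isometry from the first space into the second. It is also $B_0$-linear, if $c\in B_0$ acts on the first space by $\psi(cp)$. Disintegrate $L^2(A_0r)=\int^\oplus_{Y_0}\mathcal H_y\,dy$ with respect to this action. For almost every $y$ the right $P$-module $\mathcal H_y\otimes L^2(P)$ embeds into $L^2(P)$, so $\dim\mathcal H_y\le1$. Hence $\psi(B_0p)r$ is maximal abelian on $L^2(A_0r)$, that is, $\psi(B_0p)r=A_0r$.

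Let $f=v^*v\in B_0'\cap N$. Then $B_0f=v^*A_0v$ is maximal abelian in $fNf$, so $f(B_0'\cap N)f=B_0f$. On the other hand, $B_0'\cap N=\int^\oplus_{Y_0}L(\La_y)\,dy$, where $\La_y$ is the stabilizer of $y$. Thus, on a set of positive measure, $L(\La_y)$ has a minimal projection, which forces $\La_y$ to be finite. So some finite subgroup $F$ equals $\La_y$ on a set of positive measure. By invariance of the measure, $F$ has finitely many conjugates. Since $\La$ is icc, $F$ is trivial. By ergodicity the action is free. \hfill$\blacksquare$
\vskip 0.05in

Now $A_0$ and $B_0$ are Cartan subalgebras of $N$, and Theorem \ref{popa} provides a unitary $w\in N$ with $wA_0w^*=B_0$. By freeness, $A_0'\cap M=A$ and $B_0'\cap M=B$. Hence $wAw^*=B$.
\end{proof}

\noindent{\bf Remark.} Fibrewise mixing was used only to obtain $B_0\prec_NA_0$. Mixing suffices for this if $\G$ is icc and acts by left translations on a compact group $X_0=K$. Indeed, $\La\ca Y_0$ is then compact by \cite[Theorem 4.12]{CD19}. As $\La$ is icc, $B_0$ consists exactly of the elements of $N$ that are almost periodic under conjugation by $\La$. The right translations $\rho_k\in\operatorname{Aut}(N)$ fix $P$ pointwise, so they preserve $B_0$. By \eqref{fourier},
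\[
\int_K\|E_N(a\rho_k(z)a')\|_2^2\,dk=\sum_g\|E_{A_0}(a\sigma_g(a'))\|_2^2\,\|E_{A_0}(zu_g^*)\|_2^2 .
\]
If unitaries $z_n\in B_0$ escaped, the proof of Lemma \ref{mixlem} would therefore give $\int_K\|E_N(b^*\rho_k(z_n)b)\|_2^2\,dk\to0$, contradicting \eqref{central}.

\subsection{Applications to entropy}

Let $\G\ca X$ be free and ergodic, let $\mathcal F$ be an invariant $\sigma$-algebra, and let $\xi$ be a family of sets. The outer Rokhlin entropy $h(\xi|\mathcal F)$ is the infimum of the Shannon entropies $H(\mathcal P|\mathcal F)$ over the countable partitions $\mathcal P$ whose translates, together with $\mathcal F$, generate a $\sigma$-algebra containing $\xi$. Taking for $\xi$ all measurable sets defines $h(X|\mathcal F)$, and taking also $\mathcal F$ trivial defines $h(X)$. We use the following results.
\begin{enumerate}
\item[(i)] If $\mathcal F_0\subseteq\mathcal F_1\subseteq\cdots$ are invariant, then $h(\bigvee_n\mathcal F_n|\mathcal F_0)\le\sum_nh(\mathcal F_{n+1}|\mathcal F_n)$ \cite{AS17}.
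\item[(ii)] There are free factors of arbitrarily small Rokhlin entropy. For amenable $\G$, $h(X)$ is the Kolmogorov--Sinai entropy \cite{ST14}.
\item[(iii)] Let $X_0$ be a factor, and let $\mathcal H\subseteq L^2(X)$ be a closed subspace invariant under $L^\infty(X_0)$ and $\G$. If no nonzero invariant subspace of $\mathcal H$ embeds into $L^2(X_0)\otimes\ell^2(\G)$, equivariantly for $L^\infty(X_0)$ and $\G$, then the $\sigma$-algebra generated by $\mathcal H$ has zero outer entropy relative to $X_0$ \cite[Theorem 4.1]{Se18}.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{ent}]
Let $0<\ve<h(X)$, and take a free factor $X_1$ with $h(X_1)<\ve$. By (i), the sets of zero outer entropy relative to $X_1$ define a factor $X_0$ above $X_1$, which contains every set of zero outer entropy relative to $X_0$. Also by (i), $h(X|X_0)\ge h(X)-\ve>0$. So $X_0$ is free and $X\to X_0$ is nontrivial. By (iii) and a maximality argument, $L^2(X)\ominus L^2(X_0)$ embeds into $L^2(X_0)\otimes\ell^2(\G)^{\oplus\infty}$. By Lemma \ref{suff} the extension is fibrewise mixing. Part 1 now follows from Theorem \ref{A}.

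For part 2, consider the setting \eqref{setting} with $h(X)>0$, and apply Theorem \ref{cartan} to this $X_0$. The number $h(X|X_0)$ is the infimum of $H(\mathcal P|A_0)$ over the partitions $\mathcal P\subset A$ which together with $N$ generate $M$. The same description applies to $h(Y|Y_0)$. Conjugating by $w\in N$ shows that the two numbers agree; this is an instance of the orbit equivalence principle of Rudolph and Weiss \cite{RW00}. Hence $h(Y)\ge h(Y|Y_0)\ge h(X)-\ve$. So $h(Y)\ge h(X)$, which also holds when $h(X)=0$. Equality follows by symmetry.
\end{proof}

\section{Actions of abelian groups with a mixing factor}

We begin with the gap estimate, which is valid for every group.

\begin{lem}\label{gap}
Let $M=A\rtimes_\sigma\G$ with $A$ abelian, and let $p_1,\dots,p_m\in A$ be a partition of unity by projections such that
\begin{equation}\label{unif}
\sum_i\tau(p_i\sigma_s(p_i))\le\ve^2\quad\text{for all }s\in\G\setminus\{1\}.
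\end{equation}
Let $\Theta$ be an automorphism of $M$ with $\Theta(L(\G))=L(\G)$ and $\sum_i\|\Theta(p_i)-p_i\|_2\le\ve$. Then for every $g\in\G$ the number $r=|\tau(\Theta(u_g)u_g^*)|$ satisfies
\[
r\sqrt{1-r^2}\le5\ve .
\]
\end{lem}

\begin{proof}
Put $q_i=\sigma_g(p_i)$ and $w=\Theta(u_g)u_g^*\in L(\G)$. The maps $\Phi_p(x)=\sum_ip_ixp_i$ and $\Phi_q(x)=\sum_iq_ixq_i$ are orthogonal projections on $L^2(M)$. For $x=\sum_sx_su_s\in L(\G)$ we have
\[
\|\Phi_p(x)-\tau(x)\|_2^2=\sum_{s\ne1}|x_s|^2\sum_i\tau(p_i\sigma_s(p_i))\le\ve^2\|x\|_2^2 ,
\]
and the same holds for $\Phi_q$.

Consider $y=\sum_i\Theta(q_i)q_i$. As $\Theta(q_i)-wq_iw^*=\Theta(u_g)(\Theta(p_i)-p_i)\Theta(u_g)^*$, we have $\|y-w\Phi_q(w^*)\|_2\le\ve$. Hence
\begin{equation}\label{g1}
\|y-\overline{\tau(w)}\,w\|_2\le2\ve .
\end{equation}
Since $A$ and $\Theta(A)$ are abelian,
\[
\Theta(p_j)y-yp_j=\sum_i\Theta(q_i)(\Theta(p_j)-p_j)q_i .
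\]
The $\|\cdot\|_2$-norm of the right side is at most $\|\Theta(p_j)-p_j\|_2$. So $\|p_jy-yp_j\|_2\le2\|\Theta(p_j)-p_j\|_2$, and
\begin{equation}\label{g2}
\|\Phi_p(y)-y\|_2=\Big\|\sum_j(p_jy-yp_j)p_j\Big\|_2\le2\ve .
\end{equation}
By \eqref{g1} and \eqref{g2} we get $r\|w-\Phi_p(w)\|_2\le4\ve$. Finally,
\[
\sqrt{1-r^2}=\|w-\tau(w)\|_2\le\|w-\Phi_p(w)\|_2+\ve .\qedhere
\]
\end{proof}

Theorem \ref{B} follows from Theorem \ref{crit} and the next result.

\begin{thm}\label{cartan2}
In the setting \eqref{setting}, let $\G$ be abelian with an element $\gamma$ of infinite order. If $\G\ca X$ has a nontrivial mixing factor, then $A$ and $B$ are unitarily conjugate in $M$.
\end{thm}

\begin{proof}
Let $D\subseteq A$ be the algebra of the mixing factor. It is diffuse. For every $\ve>0$ there is a partition satisfying \eqref{unif}. Indeed, a partition of $D$ into projections of trace less than $\ve^2$ satisfies the inequality for all but finitely many $s$. Refining a partition does not increase the left side, and by freeness a refinement in $A$ takes care of the remaining $s\neq1$.

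\begin{claim}\label{cl4}
There are $g_j\in\G$ and $\mu_j\in\La$ with $g_j\to\infty$ and $\|u_{g_j}-v_{\mu_j}\|_2\to0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{cl4}.}
Consider the dual action $\Theta_t(bv_\la)=t(\la)bv_\la$ of $t\in\widehat\La$. It preserves $P$. For $n\ge0$ define a probability measure on $\La$ by $m_n(\la)=|\tau(u_\gamma^nv_\la^*)|^2$. Its Fourier transform is $\widehat m_n(t)=\tau(\Theta_t(u_\gamma^n)u_\gamma^{-n})$.

Fix $0<\ve<1/20$ and a partition as in \eqref{unif}. Let $U$ be a neighbourhood of the identity in $\widehat\La$ on which
\[
\sum_i\|\Theta_t(p_i)-p_i\|_2\le\ve\quad\text{and}\quad\|\Theta_t(u_\gamma)-u_\gamma\|_2<1/4 .
\]
Let $t\in U$ and $r_n=|\widehat m_n(t)|$. Then $r_0=1$ and $|r_{n+1}-r_n|<1/4$. By Lemma \ref{gap}, no $r_n$ lies in $[1/2,3/4]$. Hence $r_n>3/4$ for all $n$, and Lemma \ref{gap} gives $1-r_n^2\le49\ve^2$.

So the functions $|\widehat m_n|^2$ are equicontinuous at the identity. They are the Fourier transforms of the laws $\nu_n$ of $\la^{-1}\la'$, where $\la,\la'$ are independent with law $m_n$. The family $(\nu_n)$ is tight. To see this, let $\varphi(\la)$ be the average of $t(\la)$ over $t\in U$. Then $\varphi\in c_0(\La)$, $|\varphi|\le1$ and $\int\varphi\,d\nu_n\ge1-49\ve^2$. So the finite set $\{|\varphi|\ge1/2\}$ has $\nu_n$-measure at least $1-98\ve^2$.

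By Fubini's theorem, for each $\kappa>0$ there is a finite set $F_\kappa$ such that every $m_n$ gives mass $>1-\kappa$ to some translate of $F_\kappa$. Choose $\la_n$ with $m_n(\la_nF_{1/2})>1/2$. For $\kappa<1/2$ the relevant translate of $F_\kappa$ meets $\la_nF_{1/2}$, so
\[
m_n(\la_nF_{1/2}F_\kappa^{-1}F_\kappa)>1-\kappa\quad\text{for all }n.
\]
Thus $\{v_{\la_n}^*u_\gamma^n\}_n$ is relatively compact in $L^2(P)$. Take a convergent subsequence with indices $n_j$ such that $n_{j+1}-n_j\to\infty$. Then $g_j=\gamma^{n_{j+1}-n_j}$ and $\mu_j=\la_{n_{j+1}}\la_{n_j}^{-1}$ have the required properties. \hfill$\blacksquare$
\vskip 0.05in

In an ultrapower $M^\omega$ put $u=(u_{g_j})_j=(v_{\mu_j})_j$, and write $\tilde x=uxu^*$ for $x\in M$. Then $\tilde A$ commutes with $A$, $\tilde B$ commutes with $B$, and $u$ commutes with $P$. By mixing, $E_M(\tilde d)=\tau(d)$ for $d\in D$.

Let $\mathcal K\subseteq L^2(M^\omega)$ be the closed span of the vectors $\tilde dx$ with $d\in D\ominus\mathbb C$ and $x\in M$. Since $au_s\tilde d=\widetilde{\sigma_s(d)}\,au_s$ for $a\in A$ and $s\in\G$, this is an $M$-bimodule. For $d,d'\in D\ominus\mathbb C$ and $z=\sum_sz_su_s\in M$ we have
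\[
E_M(\tilde d'^*z\tilde d)=\sum_s\tau(d'^*\sigma_s(d))z_su_s .
\]
By mixing, this tends to zero in $\|\cdot\|_2$ along every escaping sequence of unitaries $z_n\in A\rtimes\G$. Hence $z_n\xi z_n^*\to0$ weakly for every $\xi\in\mathcal K$.

Suppose that $B$ contains such a sequence. Then $\mathcal K$ has no nonzero $B$-central vector. The projection onto $\mathcal K$ of an element of $\tilde B$ is $B$-central, so $\tilde B\perp\mathcal K$, and therefore $\tilde BP\perp\mathcal K$. But $\tilde BP$ spans a dense subspace of $uMu^*$, which contains the nonzero vectors $\tilde d\in\mathcal K$. This is a contradiction.

So $B\prec_MA$. As $\La\ca Y$ is free, $B$ is a Cartan subalgebra, and Theorem \ref{popa} finishes the proof.
\end{proof}

\section{Actions that fail Neshveyev--St\o rmer rigidity}

\subsection{A family of weakly mixing actions}

Let $k=\mathbb F_4=\{0,1,\zeta,\zeta^2\}$ and let $\e(c)=(-1)^{c+c^2}$, a nontrivial additive character of $k$. The pairing $(s,g)\mapsto\e(s\cdot g)$ identifies each $k^d$ with its dual group. We write $H^\perp$ for the annihilator of an additive subgroup $H$, and $S^T$ for the transpose of a matrix $S$. Define
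\[
G_0=k,\quad V_0=k^3,\quad G_{n+1}=G_n\oplus V_n\oplus V_n,\quad V_{n+1}=(V_n\oplus k)\oplus(V_n\oplus k).
\]
We view $G_n\subset G_{n+1}$ and $V_n\subset V_{n+1}$ as the first summands, and put $\G=\bigcup_nG_n\cong\bigoplus_{\mathbb N}\mathbb Z/2\mathbb Z$.

The input of the construction is an injective \emph{additive} map $S_0:G_0\to\operatorname{End}_k(V_0)$. It determines injective additive maps $S_n:G_n\to\operatorname{End}_k(V_n)$ by
\begin{equation}\label{rec}
S_{n+1}(x,v,w)=\begin{pmatrix}S_n(x)&v\\0&0\end{pmatrix}\oplus\begin{pmatrix}S_n(x)^T&w\\0&0\end{pmatrix}.
\end{equation}
Let $X_n$ be the set $G_n$ with the uniform measure, and put $\chi^n_s(\xi)=\e(s\cdot\xi)$ for $s\in G_n$. By additivity of $S_n$ there is a unique map $\pi_n:X_{n+1}\to X_n$ such that
\begin{equation}\label{pi}
\chi^n_s(\pi_n(\xi,y,z))=\e(s\cdot\xi)\,\e(y\cdot S_n(s)z)\quad\text{for all }s\in G_n .
\end{equation}
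It has the form $\pi_n(\xi,y,z)=\xi+\beta_n(y,z)$. So it preserves the measure and commutes with translations by $G_n$. Let $X=\varprojlim X_n$. An element of $G_m$ acts on $X$ by translating all coordinates of index $n\ge m$. This defines a free pmp action $\G\ca^\sigma X$.

We regard the $\chi^n_s$ as functions on $X$. The Fourier transform of $(y,z)\mapsto\e(y\cdot Sz)$ is supported on $\im S\times\im S^T$ and has constant modulus there. Given a nonzero $t\in G_m$, consider therefore the Markov chain
\[
s_m=t,\qquad s_{n+1}=(s_n,v_n,w_n),
\]
where, given $s_n$, the pair $(v_n,w_n)$ is uniform on $\im S_n(s_n)\times\im S_n(s_n)^T$. By \eqref{pi}, for $n\ge m$ we have $\chi^m_t=\sum_{s\in G_n}c_s\chi^n_s$ with $|c_s|^2=\mathbb P(s_n=s)$. In particular,
\begin{equation}\label{coef}
\langle\sigma_g\chi^m_t,\chi^m_t\rangle=\mathbb E\,\e(g\cdot s_n)\quad\text{for }g\in G_n .
\end{equation}

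\begin{lem}
The action $\G\ca X$ is weakly mixing.
\end{lem}

\begin{proof}
Since $S_n(s_n)\ne0$, each step of the chain has at least $16$ equally likely outcomes. An eigenfunction $f$ of $\G$ is orthogonal to all but at most one of the $\chi^n_s$, $s\in G_n$. Hence $|\langle\chi^m_t,f\rangle|^2\le16^{m-n}\|f\|_2^2$ for all $n\ge m$. So $f$ is orthogonal to every $\chi^m_t$ with $t\ne0$, and is constant.
\end{proof}

Let $J(a,b,c)=(b,c,0)$ on $V_0$. The actions $\G\ca X$ and $\G\ca X'$ of Theorem \ref{C} are those associated with
\[
S_0(x)=xJ\qquad\text{and}\qquad S_0'(x)=xJ+x^2J^2 .
\]
Both maps are additive, since the characteristic is $2$, but only the first is $k$-linear. As $J^3=0$, we have
\begin{equation}\label{inv0}
(1+S'_0(x))(1+S_0(x))=1 .
\end{equation}
Objects attached to the second action will carry a prime.

\subsection{The isomorphism of the inclusions}

\begin{proof}[Proof of Theorem \ref{C}, part 1]
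The factor $L^\infty(X)\rtimes\G$ is generated by the increasing sequence of matrix algebras $M_n=L^\infty(X_n)\rtimes G_n\cong\mathbb B(\ell^2G_n)$. The minimal projections of $L(G_n)$ are the projections $p_x$ onto $\mathbb C\chi^n_x$, $x\in G_n$. We first describe the inclusion $\iota_n:M_n\to M_{n+1}$ in terms of $\ell^2G_{n+1}=\ell^2G_n\otimes\ell^2(V_n\oplus V_n)$.

The functions $f_{v,z}(y,z')=\e(v\cdot y)\delta_{z,z'}$ form an orthogonal basis of $\ell^2(V_n\oplus V_n)$, with all vectors of the same length. For $L\in GL(V_n\oplus V_n)$ let $U(L)$ be the unitary $f_{v,z}\mapsto f_{L(v,z)}$. Put
\[
T_x=\begin{pmatrix}1&S_n(x)\\0&1\end{pmatrix},\qquad W_n=\sum_{x\in G_n}p_x\otimes U(T_x).
\]
Then $U(T_s)$ is multiplication by $\e(y\cdot S_n(s)z)$. So $\iota_n(p_x)=p_x\otimes1$ and, by \eqref{pi}, $\iota_n(\chi^n_s)=\chi^n_s\otimes U(T_s)$. Since $\chi^n_sp_x=p_{x+s}\chi^n_s$ and $T_{x+s}=T_sT_x$, we conclude that
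\begin{equation}\label{iota}
\iota_n(a)=W_n(a\otimes1)W_n^*\quad\text{for all }a\in M_n .
\end{equation}

We now construct isomorphisms $\Theta_n:M_n\to M_n'$ and bijections $\theta_n:G_n\to G_n$ such that $\Theta_{n+1}\iota_n=\iota_n'\Theta_n$ and
\begin{equation}\label{ind}
\Theta_n(p_x)=p_{\theta_n(x)},\qquad 1+S_n'(\theta_n(x))=(1+S_n(x))^{-1}\qquad(x\in G_n).
\end{equation}
By \eqref{inv0} we can take the identity maps for $n=0$. Given $\Theta_n$ and $\theta_n$, define
\[
\Theta_{n+1}=\Ad W_n'\circ\big(\Theta_n\otimes\Ad U(R)\big)\circ\Ad W_n^*,\qquad R=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
Then $\Theta_{n+1}\iota_n=\iota'_n\Theta_n$ by \eqref{iota}. Fix $x\in G_n$ and write $S=S_n(x)$, $S'=S_n'(\theta_n(x))$ and $C=1+S$. For every operator $a$ on $\ell^2(V_n\oplus V_n)$ we have $\Theta_{n+1}(p_x\otimes a)=p_{\theta_n(x)}\otimes U(L)aU(L)^*$, where, by \eqref{ind},
\[
L=T'_{\theta_n(x)}RT_x^{-1}=\begin{pmatrix}1+S'&S+S'+S'S\\1&1+S\end{pmatrix}=\begin{pmatrix}C^{-1}&0\\1&C\end{pmatrix}.
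\]
The characters of $V_n\oplus V_n$ are the functions $h_{v,w}=\sum_z\e(w\cdot z)f_{v,z}$. Substituting $z'=v+Cz$ gives
\[
U(L)h_{v,w}=\sum_z\e(w\cdot z)f_{C^{-1}v,\,v+Cz}=\e(w\cdot C^{-1}v)\,h_{C^{-1}v,\,(C^T)^{-1}w}.
\]
So the first identity in \eqref{ind} holds at level $n+1$ with
\[
\theta_{n+1}(x,v,w)=\big(\theta_n(x),\,C^{-1}v,\,(C^T)^{-1}w\big).
\]
The second follows from \eqref{rec}, because in characteristic $2$
\[
\begin{pmatrix}C&v\\0&1\end{pmatrix}^{-1}=\begin{pmatrix}C^{-1}&C^{-1}v\\0&1\end{pmatrix},
\]
and likewise with $C^T,w$ in place of $C,v$.

The maps $\Theta_n$ preserve the trace, so they extend to a $*$-isomorphism $L^\infty(X)\rtimes\G\to L^\infty(X')\rtimes\G$. It maps each $L(G_n)$ onto $L(G_n)$, and hence $L(\G)$ onto $L(\G)$.
\end{proof}

\subsection{A spectral invariant}

For an action $\G\ca^\sigma X$, let $\mathcal E(X)$ be the set of finite subgroups $F\le\G$ such that the projection $\Pi_F=|F|^{-1}\sum_{g\in F}\sigma_g$ of $L^2(X)$ is a weak limit of operators $\sigma_g$, $g\in\G$. An automorphism of $\G$ that makes the two Koopman representations equivalent carries $\mathcal E(X)$ onto $\mathcal E(X')$. Thus part 2 of Theorem \ref{C} follows from the next two lemmas.

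\begin{lem}
Every member of $\mathcal E(X)$ is a $k$-subspace of $\G$. In particular, the order of any intersection of members of $\mathcal E(X)$ is a power of $4$.
\end{lem}

\begin{proof}
Fix a nonzero $t\in G_m$ and consider the chain $(s_n)$ started at $t$. Call an event \emph{polarized} if its probability is $1$ or at most $1/4$. An intersection of two polarized events is polarized.

\begin{claim}\label{cl5}
For $n\ge m$ and $a\in V_n$, the events $\{S_n(s_n)a=0\}$ and $\{S_n(s_n)^Ta=0\}$ are polarized.
\end{claim}

\noindent\emph{Proof of Claim \ref{cl5}.}
For $n=m$ the events are deterministic. Assume the claim for $n$. Let $a=(a_1,c_1,a_2,c_2)\in V_{n+1}$ and write $S=S_n(s_n)\ne0$. By \eqref{rec},
\[
\begin{split}
S_{n+1}(s_{n+1})a&=(Sa_1+c_1v_n,\ 0,\ S^Ta_2+c_2w_n,\ 0),\\
S_{n+1}(s_{n+1})^Ta&=(S^Ta_1,\ v_n\cdot a_1,\ Sa_2,\ w_n\cdot a_2).
\end{split}
\]
Given $s_n$, each of $v_n$ and $w_n$ is uniform on a nonzero $k$-vector space. So if $(c_1,c_2)\ne0$, the first vector vanishes with probability at most $1/4$. If $(c_1,c_2)=0$, it vanishes exactly when $Sa_1=0$ and $S^Ta_2=0$. Since $v_n\in\im S$ and $w_n\in\im S^T$, the second vector vanishes exactly when $S^Ta_1=0$ and $Sa_2=0$. These events are polarized by the induction hypothesis. \hfill$\blacksquare$

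\begin{claim}\label{cl6}
Let $g\in G_n$ with $n\ge m$. If $|\mathbb E\,\e(g\cdot s_n)|>1/4$, then $g\cdot s_n\in k$ is almost surely constant.
\end{claim}

\noindent\emph{Proof of Claim \ref{cl6}.}
Write $g=(g_m,a_m,b_m,\dots,a_{n-1},b_{n-1})$ with $g_m\in G_m$ and $a_i,b_i\in V_i$. Then
\[
g\cdot s_n=g_m\cdot t+\sum_{i=m}^{n-1}(a_i\cdot v_i+b_i\cdot w_i).
\]
Let $\Omega_i=\{S_i(s_i)^Ta_i=0,\ S_i(s_i)b_i=0\}$. Given $s_i$, the $i$-th summand is zero on $\Omega_i$ and uniformly distributed on $k$ off $\Omega_i$. If all the $\Omega_i$ have probability $1$, then $g\cdot s_n$ is constant. Otherwise take the largest $i$ with $\mathbb P(\Omega_i)<1$. The later summands vanish almost surely, and the earlier ones are determined by $s_i$. Conditioning on $s_i$ and using Claim \ref{cl5}, we get $|\mathbb E\,\e(g\cdot s_n)|\le\mathbb P(\Omega_i)\le1/4$. \hfill$\blacksquare$
\vskip 0.05in

Since $S_0$ is $k$-linear, so are all the $S_n$. Hence $(\zeta s_n)$ is the chain started at $\zeta t$. By \eqref{coef} and Claim \ref{cl6}, for every $g\in\G$,
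\begin{equation}\label{impl}
|\langle\sigma_g\chi^m_t,\chi^m_t\rangle|>1/4\quad\Longrightarrow\quad|\langle\sigma_g\chi^m_{\zeta t},\chi^m_{\zeta t}\rangle|=1 .
\end{equation}
Now let $F\in\mathcal E(X)$, say $F\subseteq G_m$, and take its annihilator in $G_m$. The number $\langle\Pi_F\chi^m_t,\chi^m_t\rangle$ is $1$ for $t\in F^\perp$ and $0$ otherwise. Passing to the limit in \eqref{impl} shows that $\zeta F^\perp\subseteq F^\perp$. So $F^\perp$ is a $k$-subspace, and hence so is $F$.
\end{proof}

\begin{lem}
There are three members of $\mathcal E(X')$ whose intersection has order $8$.
\end{lem}

\begin{proof}
For $j\in V_0$ put $b=(j,1,0,0)\in V_1$ and
\[
H_j=\{s\in G_1:S'_1(s)b=0\}=\{(x,S_0'(x)j,w):x\in k,\ w\in V_0\}.
\]
We first show that $F_j=H_j^\perp\subseteq G_1$ belongs to $\mathcal E(X')$. For $n\ge1$ view $b$ in $V_n$, and let $g_n=(0,0,b)\in G_{n+1}$. By \eqref{pi}, $\sigma'_{g_n}$ multiplies $\chi^n_s$ by $\e(y\cdot S_n'(s)b)$. So for $s,s'\in G_n$ the number $\langle\sigma'_{g_n}\chi^n_s,\chi^n_{s'}\rangle$ is $1$ if $s=s'$ and $S'_n(s)b=0$, and is $0$ otherwise. By \eqref{rec}, $S_n'(s)b=0$ exactly when the $G_1$-component of $s$ lies in $H_j$. Hence $\sigma'_{g_n}$ and $\Pi_{F_j}$ have the same compression to $L^2(X'_n)$. Therefore $\sigma'_{g_n}\to\Pi_{F_j}$ weakly.

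Take $j=(0,0,1)$ and $l=(0,1,\zeta)$. Then
\[
S_0'(x')j=(x'^2,x',0),\qquad S_0'(x)l=(x+\zeta x^2,\zeta x,0).
\]
These vectors are equal exactly when $x'=\zeta x$ and $x^2=x$. So the two subgroups $S_0'(k)j$ and $S_0'(k)l$, each of order $4$, meet in a subgroup of order $2$. Their sum $\Sigma$ has order $8$, and hence index $8$ in $V_0$. Since $H_0+H_j+H_l=k\oplus\Sigma\oplus V_0$, its annihilator $F_0\cap F_j\cap F_l$ has order $8$.
\end{proof}

\subsection{Profinite actions of icc groups}

An action of a compact group $K$ on a factor $M$ is \emph{minimal} if it is faithful and $(M^K)'\cap M=\mathbb C$. By \cite{MT06}, any two minimal actions of a compact metrizable group on the hyperfinite II$_1$ factor are conjugate.

\begin{proof}[Proof of Proposition \ref{D}]
Let $K=\mathbb Z_3\rtimes\mathbb Z_3^\times$ be the affine group of the $3$-adic integers. A positive integer $n\equiv2\pmod9$ generates a dense subgroup of $\mathbb Z_3^\times$. So the icc group $\G_n=\mathbb Z[1/n]\rtimes n^{\mathbb Z}$ is dense in $K$, and its left translation action on $K$ is free, ergodic and profinite. The groups $\G_n$ are distinguished by their abelianizations $\mathbb Z\times\mathbb Z/(n-1)\mathbb Z$.

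As $\G_n$ is amenable, $L^\infty(K)\rtimes\G_n$ is the hyperfinite II$_1$ factor. Right translations give a faithful action of $K$ on it, with fixed point algebra $L(\G_n)$. This subalgebra has trivial relative commutant, because $\G_n$ is icc and acts ergodically. So these actions of $K$ are minimal, hence conjugate, and a conjugacy matches the fixed point algebras.
\end{proof}

\noindent{\bf Final remarks.} 1) Mixing cannot be relaxed to weak mixing in Theorem \ref{A}, even over a profinite base. Let $\G_2\ca Z$ be a Bernoulli action. The product actions $\G_n\times\G_2\ca K\times(K\times Z)$ are nontrivial weakly mixing extensions of free profinite actions of pairwise non-isomorphic icc groups. By the preceding proof, their inclusions are all isomorphic.

\vskip 0.04in
\noindent 2) Two cases are not settled here. One is that of general mixing actions of icc groups or of abelian torsion groups. The other is that of weakly mixing actions of $\mathbb Z$ to which neither Theorem \ref{A} nor Theorem \ref{B} applies. By Corollary \ref{ent}, a counterexample in either case would have zero entropy.

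\end{document}
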